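\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\p}{\partial}
\newcommand{\htop}{\operatorname{h_{top}}}
\newcommand{\CF}{\operatorname{CF}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title{From a Single Floer Barcode to Topological Entropy}
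\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the topological entropy of a smooth Hamiltonian diffeomorphism of a closed surface from below using its Floer barcode, without passing to iterates. Namely, the number of bars longer than $\eps$ is at most $e^{\htop}$ times a universal polynomial in $1/\eps$ and the $C^1$-length of a generating isotopy. In positive genus this length can be replaced by a quantity read off from the graded barcode itself. The bound is sharp on the exponential scale. It implies that barcodes grow polynomially under iteration whenever the entropy vanishes, which answers a question of \c Cineli, Ginzburg and G\"urel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that on a closed surface one Floer barcode suffices to bound topological entropy from below.

Let $b_\eps(\varphi)$ be the number of bars longer than $\eps$ in the Floer barcode of a Hamiltonian diffeomorphism $\varphi$. Barcode entropy, introduced by \c Cineli, Ginzburg and G\"urel in \cite{CGG:Entropy}, is the limit as $\eps\to0$ of the exponential growth rate of $b_\eps(\varphi^k)$. They proved that it never exceeds $\htop(\varphi)$, with equality on surfaces. In \cite{CGG:Metric} they sharpened the upper bound, in the Lagrangian setting, to the metric entropy of a pseudo-chord measure.

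These upper bounds pass through volume growth and Yomdin's theorem \cite{Yo}. They have the form $b_\eps(\varphi^k)\le e^{k(h+o(1))}$, with an error term depending on $\varphi$. Thus they allow no conclusion about entropy from the barcode of a given iterate, however large it is. They also say little when the entropy is zero. In \cite[Sec.~2.2]{CGG:Growth} it is conjectured that $b_\eps(\varphi^k)$ grows at most polynomially for autonomous or integrable maps of surfaces, and the growth rate for other zero-entropy maps in positive genus is raised as an open question.

We prove the inequality
$$
b_\eps(\varphi)\le C\Big(\frac{1+\|\varphi\|}{\eps}\Big)^{N}e^{\htop(\varphi)},
$$
where $\|\varphi\|$ is the $C^1$-length of an isotopy generating $\varphi$, and $C$ and $N$ do not depend on $\varphi$ or $\eps$. Under iteration the first factor grows polynomially, so all exponential growth is carried by the entropy. In positive genus there is a version involving nothing but the graded barcode and the entropy.

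The proof does not estimate the volume of the graph. We first concentrate the area near periodic orbits. Teichm\"uller theory then provides a cover of the surface by small discs and annuli whose boundaries meet their images, after a perturbation, about $e^{\htop}$ times. The main new point is that these intersections control the number of long bars. Rotating one element of the cover by many full turns is a small change in Hofer's metric, yet it moves the fixed points inside into degrees or homotopy classes where no long bar can live.

\section{Main results}

\subsection{Barcodes and barcode entropy}\label{sec:barcodes}
Throughout, $\Sigma$ is a closed connected surface of genus $g$ with an area form $\omega$ of total area one and a fixed background metric of constant curvature. Hamiltonian diffeomorphisms are $C^\infty$, and logarithms are natural. Set
$$
\|\varphi\|:=\inf\int_0^1\|X_t\|_{C^1}\,dt ,
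$$
where the infimum is over time-dependent Hamiltonian vector fields generating $\varphi$. Clearly $\|\varphi^k\|\le k\|\varphi\|$.

Let $\Lambda_0$ be the Novikov ring of series $\sum f_iT^{a_i}$ with $f_i\in\F_2$ and $0\le a_i\to\infty$, and let $\fm$ be its maximal ideal. For a non-degenerate symplectomorphism $\phi$ of $\Sigma$, the Floer complex $\CF(\phi)$ is the free $\Lambda_0$-module generated by \emph{all} fixed points. Its differential $d$ counts Floer trajectories with weight $T^{\text{energy}}$. The complex is a direct sum of copies of $\Lambda_0$, the infinite bars, and of complexes $T^\beta\colon\Lambda_0\to\Lambda_0$, the bars of length $\beta$; see \cite{UZ}. We denote by $b_\eps(\phi)$ the number of bars longer than $\eps$.

When $g\ge1$ and $\phi$ is Hamiltonian, the complex is graded by \emph{bidegrees} $(\alpha,j)$. Here $\alpha$ is the free homotopy class of an orbit and $j$ is its Conley--Zehnder index with respect to a reference trivialization in the class $\alpha$. Bidegrees do not depend on the isotopy, since the Hamiltonian group is simply connected. A bar has the bidegree of the cycle generating it.

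We use three known properties of the spectral norm $\gamma$, which is bounded from above by Hofer's norm.
\begin{itemize}
\item[(S1)] If $\gamma(\phi'\phi^{-1})<\delta$, then $b_{\eps+\delta}(\phi)\le b_\eps(\phi')$. For $g\ge1$ this holds in each bidegree separately. See \cite{KS}; the interleaving maps there are products with cycles representing the unit, and hence preserve bidegree.
\item[(S2)] The norm $\gamma$ is $C^0$-continuous; \cite{Sey}.
\item[(S3)] If $g\ge1$ and $\sigma$ is supported in a disjoint union of discs, each of area at most $a<1/2$, then $\gamma(\sigma)\le2a$. This follows from the max formula \cite[Thm.~45]{HLS} and the energy--capacity inequality.
\end{itemize}
By (S1), barcodes extend by continuity to degenerate maps. The barcode entropy is
$$
\hbar(\varphi):=\lim_{\eps\to0+}\limsup_{k\to\infty}\frac{\log b_\eps(\varphi^k)}{k},
$$
and by \cite[Thm.~C]{CGG:Entropy},
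\begin{equation}\label{eq:CGG}
\hbar(\varphi)=\htop(\varphi).
\end{equation}

\subsection{Entropy from one barcode}
Below, $C$ stands for constants depending only on $\Sigma$ and the background structures, and $N$ for absolute constants. Both may change from line to line.

\begin{Theorem}\label{thm:main}
For every Hamiltonian diffeomorphism $\varphi$ of a closed surface and every $0<\eps\le1$,
\begin{equation}\label{eq:main}
b_\eps(\varphi)\le C\Big(\frac{1+\|\varphi\|}{\eps}\Big)^{N}e^{\htop(\varphi)}.
\end{equation}
\end{Theorem}

In positive genus, the isotopy can be eliminated. Define the \emph{width} $w_\eps(\varphi)$ as the least $w\ge1$ with the following two properties. Every bar longer than $\eps$ lies in a free homotopy class containing a loop of length at most $w$, and the indices of any two such bars in the same class differ by at most $w$.

\begin{Theorem}\label{thm:intrinsic}
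Let $g\ge1$. For every Hamiltonian diffeomorphism $\varphi$ and every $0<\eps\le1/3$,
$$
\htop(\varphi)\ge\log b_{3\eps}(\varphi)-N\log\frac{w_\eps(\varphi)}{\eps}-C .
$$
\end{Theorem}

For $g\ge1$, Theorem \ref{thm:main} follows from Theorem \ref{thm:intrinsic} and the estimate
\begin{equation}\label{eq:width}
w_\eps(\varphi)\le C(1+\|\varphi\|).
\end{equation}
To see \eqref{eq:width}, let $L$ be the $C^1$-length of an isotopy generating a non-degenerate approximation of $\varphi$. Its orbits have length at most $L$, and the linearized flow turns by $O(L)$ in a parallel frame. The holonomies of two homotopic orbits differ by the total curvature of a cylinder joining them. This is zero on the torus and $O(L)$ on a hyperbolic surface, by the linear isoperimetric inequality.

\subsection{Barcode growth}
Applying \eqref{eq:main} to the iterates and using \eqref{eq:CGG}, we obtain the following.

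\begin{Corollary}\label{cor:growth}
For all $k\ge1$ and $0<\eps\le1$,
$$
b_\eps(\varphi^k)\le C\Big(\frac{k(1+\|\varphi\|)}{\eps}\Big)^{N}e^{k\htop(\varphi)}.
$$
In particular, there is no intermediate growth. Either $b_\eps(\varphi^k)=O(k^N)$ for every $\eps>0$, or $\limsup_k k^{-1}\log b_\eps(\varphi^k)>0$ for all small $\eps$. The first case occurs exactly when $\htop(\varphi)=0$.
\end{Corollary}

Flows on surfaces have zero entropy \cite{You}, so this settles the conjecture from \cite{CGG:Growth} for all autonomous maps, as well as the question about other zero-entropy maps. Next, any lower bound on entropy is witnessed by one barcode, in a stable way.

\begin{Corollary}\label{cor:stable}
Let $g\ge1$ and $h<\htop(\varphi)$. Then there are $k$ and $\delta>0$ with the following property. If the barcodes of $\psi^k$ and $\varphi^k$ are $\delta$-close in the bottleneck distance in every bidegree, then $\htop(\psi)>h$.
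\end{Corollary}

\begin{proof}
By \eqref{eq:CGG}, there are $h'>h$ and a small $\eps$ such that $b_{4\eps}(\varphi^k)\ge e^{kh'}$ for infinitely many $k$. For $\delta=\eps/10$ we have $b_{3\eps}(\psi^k)\ge b_{4\eps}(\varphi^k)$ and $w_\eps(\psi^k)\le w_{\eps/2}(\varphi^k)=O(k)$. Apply Theorem \ref{thm:intrinsic} to $\psi^k$ with $k$ large.
\end{proof}

\begin{Remark}[Related results]
Theorem \ref{thm:main} is a counterpart for barcodes of the bound on Nielsen numbers by the entropy of a mapping class; see \cite{Iv}, and \cite{CC} for Floer homology. Here, however, the mapping class is trivial and no invariant set of punctures is given. Entropy bounds from special Hofer-geometric configurations appear in \cite{Kh,CM}. A finite-time criterion for positive entropy in terms of Bowen balls is proved in \cite{FZ}. Polynomial barcode growth was established in \cite{BG} for convex, concave and real analytic toric-integrable systems. Corollary \ref{cor:stable} strengthens, in positive genus, the lower semi-continuity of entropy in Hofer's metric proved in \cite{AM}.
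\end{Remark}

\begin{Remark}[Scope]
One may replace $\htop(\varphi)$ in our results by the metric entropy of an ergodic measure of maximal entropy. Such a measure exists by \cite{Ne} and is pseudo-periodic by \cite{CGG:Metric}. Thus \eqref{eq:main} is a finite-time form of the absolute inequality from \cite{CGG:Metric}. We make no claim about Lagrangian barcodes or higher dimensions, and we have not tried to optimize $N$.
\end{Remark}

\section{Proofs and refinements}

\subsection{Proof of Theorem \ref{thm:intrinsic}}\label{sec:outline}
We reduce the theorem to three propositions. Stating them requires some definitions.

Let $P$ be a finite invariant set of a diffeomorphism $\psi$, with $\#P\ge4$. Denote by $\lambda(\psi,P)\ge1$ the largest stretch factor of a pseudo-Anosov component of the mapping class of $\psi$ on $\Sigma\setminus P$; it is $1$ if there is no such component. We need two classical facts. First,
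\begin{equation}\label{eq:Bowen}
\lambda(\psi,P)\le e^{\htop(\psi)};
\end{equation}
see \cite{Bo,Boy}. Second, the infimum of the quasiconformal dilatations in the mapping class, taken over all complex structures on $\Sigma$, equals $\lambda(\psi,P)^2$; see \cite{Be}.

A \emph{marked map} is a pair $(\psi,\nu)$ of the following kind. The map $\psi$ is Hamiltonian, $\nu$ is an invariant probability measure with finite support $P$ and zero rotation vector in $H_1(\Sigma;\R)$, and near $P$ the map $\psi$ is the identity in suitable Darboux charts centered at the points of $P$. For small $r>0$, let $\nu_r$ be the $2$-form obtained by spreading each atom of $\nu$ over the disc of radius $r$ in these charts, using the same radial bump. For $0<\eta<1$ set
$$
\omega_{r,\eta}:=\eta\,\omega+(1-\eta)\nu_r .
$$
This is a $\psi$-invariant area form of total area one and zero rotation vector. Since flux is dual to the rotation vector, $\psi$ is also Hamiltonian with respect to $\omega_{r,\eta}$.

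\begin{Proposition}\label{prop:approx}
For every Hamiltonian diffeomorphism $\varphi$ and every small $a>0$ there is a marked map $(\psi,\nu)$ such that:
\begin{enumerate}
\item all atoms of $\nu$ have mass at most $a$;
\item $\lambda(\psi,P)\le e^{\htop(\varphi)+1}$ and $\|\psi\|\le C(1+\|\varphi\|)$;
\item for all small $r$ and $\eta$ there is a diffeomorphism $\theta$, isotopic to the identity, with $\theta_*\omega_{r,\eta}=\omega$ and $\gamma(\theta\psi\theta^{-1}\varphi^{-1})<a$.
\end{enumerate}
When $\Sigma=S^2$, we may also assume that $\psi$ is the identity near a point $p\notin P$ and that $\lambda(\psi,P\cup\{p\})\le e^{\htop(\varphi)+1}$.
\end{Proposition}

Assume now that $g\ge1$. A \emph{cell} is a smoothly embedded closed disc or annulus. A non-contractible annulus is required to come with a core circle dividing it into two parts of equal area, its \emph{bisector}. The \emph{walls} of a cell are its boundary circles and its bisector. A \emph{cover} is a finite collection of cells whose interiors cover $\Sigma$; we write $\Gamma$ for the union of all walls. A map $\phi$ is \emph{in general position} if it is non-degenerate, has no fixed points on $\Gamma$, and $\phi(\Gamma)$ is transverse to $\Gamma$.

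\begin{Proposition}\label{prop:cover}
Let $g\ge1$ and let $(\psi,\nu)$ be a marked map with atoms of mass at most $a\le1/10$. Then there are arbitrarily small $r$ and $\eta$ for which the following holds in $(\Sigma,\omega_{r,\eta})$. There exist a cover by at most $Ca^{-N}$ cells of area at most $2a$ and a Hamiltonian diffeomorphism $\phi$ in general position such that
$$
\gamma(\phi\psi^{-1})<5a\quad\text{and}\quad\#\big(\Gamma\cap\phi(\Gamma)\big)\le Ca^{-N}\lambda(\psi,P).
$$
The constant $C$ depends only on $g$.
\end{Proposition}

\begin{Proposition}\label{prop:count}
Let $g\ge1$. There is a constant $C_0$, depending only on the background metric, such that the following holds for any area form of total area one. Let $\phi$ be a Hamiltonian diffeomorphism in general position with respect to a cover by $n$ cells of area at most $2a$. If $w_{\eps/2}(\phi)\le w$ and $C_0wa<\eps<1$, then
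$$
b_\eps(\phi)\le C_0\,n\,w^2\,\#\big(\Gamma\cap\phi(\Gamma)\big).
$$
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{thm:intrinsic}]
Given $w\ge1$ and $0<\eps\le1/3$, set
\begin{equation}\label{eq:a}
a:=\frac{\eps}{(C_0+25)\,w}.
\end{equation}
Let $(\psi,\nu)$ be a marked map with atoms of mass at most $a$, and take $r$, $\eta$ and $\phi$ from Proposition \ref{prop:cover}. Let $\psi'$ be a Hamiltonian diffeomorphism of $(\Sigma,\omega_{r,\eta})$ with $\gamma(\psi'\psi^{-1})<a$ and $w_\eps(\psi')\le w$. Then $\gamma(\phi\,\psi'^{-1})<\eps/4$, and (S1) gives $w_{5\eps/4}(\phi)\le w$ and $b_{3\eps}(\psi')\le b_{5\eps/2}(\phi)$. By Proposition \ref{prop:count},
\begin{equation}\label{eq:core}
b_{3\eps}(\psi')\le C(w/\eps)^N\lambda(\psi,P).
\end{equation}
It remains to take $w=w_\eps(\varphi)$, the marked map from Proposition \ref{prop:approx}, and $\psi'=\theta^{-1}\varphi\,\theta$.
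\end{proof}

\subsection{Periodic measures: proof of Proposition \ref{prop:approx}}
The next lemma is Prasad's generic equidistribution theorem \cite{Pr}, modelled on \cite{Ir}, with the added requirement that the rotation vectors vanish. As in those works, it is derived from a Weyl law.

\begin{Lemma}\label{lem:equi}
For a $C^\infty$-dense set of Hamiltonian diffeomorphisms, $\omega$ is a weak$^*$ limit of finitely supported invariant probability measures with zero rotation vector.
\end{Lemma}

\begin{proof}
An \emph{orbit set} of degree $\ell$ of a Hamiltonian $H$ on $S^1\times\Sigma$ is a finite collection $\Theta$ of periodic orbits, with multiplicities, of total period $\ell$. We consider only orbit sets which are null-homologous in $\Sigma$. Their action is defined modulo $\Z$. We use the spectral invariants $c_\ell(H)$ of periodic Floer homology, for the identity map and large $\ell$; see \cite[Thm.~1.5]{CPZ} and \cite{EH}. They have three properties:
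\begin{itemize}
\item $c_\ell$ is Lipschitz in the $C^0$-norm;
\item $c_\ell(H)$ is an action of a null-homologous orbit set of degree $\ell$;
\item $\big(c_\ell(H')-c_\ell(H)\big)/\ell\to\int(H'-H)\,\omega\wedge dt$ as $\ell\to\infty$.
\end{itemize}

Regard $\Theta/\ell$ as a probability measure on $S^1\times\Sigma$, and let $\mathcal K(H)$ be the closed convex hull of these measures. Let $\mathcal H$ be the residual set of Hamiltonians all of whose periodic orbits, including iterated ones, are non-degenerate. On $\mathcal H$ the compact set $\mathcal K(H)$ is lower semi-continuous, and hence continuous at a generic point $H$. It suffices to show that $\omega\wedge dt\in\mathcal K(H)$ at such a point.

If not, there is a smooth function $F$ with $\int F\,\omega\wedge dt>0$ whose integrals against $\mathcal K(H')$ are bounded above by a negative constant for all $H'\in\mathcal H$ near $H$. Let $H_s$, $s\in[0,s_0]$, be a generic small perturbation of the short path $H+sF$. Then $H_s\in\mathcal H$ for almost all $s$; see \cite{Mey,Pr}. Near such an $s$, the action spectrum in degree $\ell$ consists of finitely many smooth branches modulo $\Z$, with derivatives $\int_\Theta\p_sH_s\,dt<0$. Thus the Lipschitz function $s\mapsto c_\ell(H_s)$ is non-increasing for every $\ell$. This contradicts the third property.
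\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
Entropy is upper semi-continuous in the $C^\infty$-topology; \cite{Yo,Ne}. Thus we can choose $\psi_0$ as in Lemma \ref{lem:equi}, arbitrarily close to $\varphi$, with $\htop(\psi_0)\le\htop(\varphi)+1$. Choose an invariant measure $\nu$ from the lemma so close to $\omega$ that its atoms have mass at most $a$, and let $P$ be its support. On the sphere we also pick a fixed point $p$. We may assume that $p\notin P$, since there is no condition on the rotation vector, and we treat $p$ below as one of the points of $P$.

Take Darboux charts at the points of $P$ whose differentials at the centers are conformal. The linear parts $L_q$ of $\psi_0$ in these charts satisfy $\log\|L_q\|\le C(1+\|\varphi\|)$. We undo $L_q$ by cutting off quadratic Hamiltonians, which has a $C^2$-cost $O(1+\log\|L_q\|)$ independent of the scale of the cut-off. We undo the higher order terms at an arbitrarily small cost. The result is a marked map $(\psi,\nu)$, arbitrarily $C^0$-close to $\psi_0$ and isotopic to it relative to $P$. Together with \eqref{eq:Bowen}, this gives (2).

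For (3), fix a fine triangulation. When $\nu$ is close to $\omega$ and $r$ is small, each triangle has nearly the same area with respect to $\omega_{r,\eta}$ and $\omega$. Pushing edges into adjacent triangles, we make these areas equal. Moser's theorem, applied in each triangle, then gives a diffeomorphism $\theta$ with $\theta_*\omega_{r,\eta}=\omega$, whose $C^0$-distance to the identity is of the order of the mesh. Hence $\theta\psi\theta^{-1}$ is $C^0$-close to $\varphi$, and (3) follows from (S2).
\end{proof}

\subsection{Covers with few intersections: proof of Proposition \ref{prop:cover}}
Graphs below are finite, with smooth edges. A \emph{face} is a component of the complement of a graph. We start with an elementary lemma.

\begin{Lemma}\label{lem:overlay}
Let $V$ be a closed disc with an area form. Let $\Xi$ and $G$ be graphs in $V$ with $n$ and $m$ edges, meeting $\p V$ transversely at distinct points. Then there is a Hamiltonian diffeomorphism $\sigma$, supported in the interior of $V$, such that $\sigma(\Xi)$ is transverse to $G$ and $\#(\sigma(\Xi)\cap G)\le Cn(m+1)$.
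\end{Lemma}

\begin{proof}
By Moser's theorem, it suffices to achieve the bound by a smooth isotopy relative to the boundary, at the end of which every face of $\Xi$ has its original area.

Let $U$ be a collar of $\p V$ whose area is less than that of any face of $\Xi$ and in which $G$ consists of radial segments. Push $\Xi$ into $U$ so that it lies in a small disc $D\subset U\setminus G$, except for at most $2n$ legs running along the collar to $\p V$. Each leg crosses $G$ at most $2m$ times.

Following a spanning tree of the dual graph, draw an embedded arc in $D$ which visits every face of $\Xi$ and crosses each edge at most twice. Continue it, avoiding $G$, into the disc $V'=V\setminus U$. A finger move along this arc brings at most $2n$ nested fingers into $V'$. Every face of $\Xi$ occupies at least one of the regions into which they divide $V'$.

After subdividing $G$, we can use a straight-line drawing to identify $V'$ with a square in which $G$ consists of $O(m)$ segments. Inflate the fingers to nested rectangles. Each has boundary crossing $G$ at most $O(m)$ times. The areas of the regions between them can be prescribed arbitrarily, subject to their sum, so we can give every face its original area.
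\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Put $\lambda=\lambda(\psi,P)$, and write $x\lesssim y$ when $x\le Ca^{-N}y$. Choose a complex structure on $\Sigma$ for which the Teichm\"uller map $f$, isotopic to $\psi$ relative to $P$, has dilatation $K\le4\lambda^2$. This map preserves $\nu$ and is a smooth diffeomorphism away from a finite set. In Steps 1 and 2, distances refer to the conformal metric which is hyperbolic if $g\ge2$, and flat with injectivity radius one if $g=1$. Let $\iota(x)$ be the minimum of $1$ and the injectivity radius at $x$. This is a $1$-Lipschitz function.

\step{Step 1: Balls and necks.}
This step is a variant of the compressed quadtree construction from computational geometry. Consider the closed balls $B(x,s)$ with $s\le\iota(x)/10$ and $\nu(B(x,s))>a$. Select disjoint balls of this kind one at a time, each of radius at most twice the infimum of the radii still available. The process stops after at most $1/a$ steps. Let $Q$ be the set of selected centers. Any ball $B(x,s)$ of this kind meets a selected ball of radius at most $2s$, so $\dist(x,Q)\le3s$. Therefore
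$$
\nu\big(B(x,\rho(x))\big)\le a,\quad\text{where}\quad\rho(x):=\tfrac1{10}\min\{\iota(x),\dist(x,Q)\}.
$$
We call the open balls $B(x,\rho(x)/4)$ \emph{Whitney balls}.

For $q\in Q$, mark the radius $\iota(q)/10$ and all smaller distances from $q$ to other points of $Q$. For consecutive marked radii $s<s'$ with $s'>4s$, call the annulus $\{2s\le\dist(\cdot,q)\le s'/2\}$ a \emph{neck}. The disc around $q$ of half the smallest marked radius is also a neck. On these necks, $\rho$ is comparable to $\dist(\cdot,q)$. Suppose that $x$ lies in none of them, that $q$ is the point of $Q$ nearest to $x$, and that $\dist(x,q)\le\iota(q)/20$. Then $\dist(x,q)$ and $\rho(x)$ are comparable to a marked radius. Such points are covered by $O(1)$ Whitney balls per marked radius.

At all remaining points, $\rho$ is comparable to $\iota$. Those in the thick part of $\Sigma$ are covered by $O(1)$ Whitney balls. The thin part consists of at most $3g-3$ standard collars; for $g=1$ we regard the whole torus as one collar, cut along a shortest geodesic. A collar is conformally a flat cylinder of circumference one, and its metric is comparable to $\iota$ times the flat metric. Mark the two end circles and the circles through points of $Q$. The annuli at flat distance at least one from all marked circles are also called necks, and $\rho$ is comparable to $\iota$ on them. The remaining points are covered by $O(1)$ Whitney balls per marked circle.

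Thus $\Sigma$ is covered by $\lesssim1$ Whitney balls and $\lesssim1$ necks. Each neck is foliated by circles, and each such circle is covered by $O(1)$ Whitney balls. Cut every neck along $\lesssim1$ of its circles into pieces whose interiors have mass at most $a$. Add Whitney balls covering the boundaries of the pieces. Then shrink the pieces slightly, so that their boundaries miss $P$ and are still covered.

A non-contractible piece has exactly one circle bisecting its $\omega_{r,\eta}$-area. Passing to subsequences, we may assume that these circles converge as first $\eta\to0$ and then $r\to0$. Add Whitney balls covering the limit circles. From now on, $r$ and then $\eta$ are taken sufficiently far along these subsequences.

\step{Step 2: Random circles.}
Let $x_i$ be the centers of all the chosen Whitney balls, and let $\rho_i=\rho(x_i)$. Consider the closed balls $D_i\subset V_i$ centered at $x_i$ whose radii are independent and uniformly distributed in $[\rho_i/4,\rho_i/3]$ and $[\rho_i/2,\rho_i]$, respectively. The function $u_i=\dist(\cdot,x_i)/\rho_i$ has bounded Dirichlet integral over $B(x_i,\rho_i)$. By the area formula and the Cauchy--Schwarz inequality,
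$$
\mathbb E\,\#\big(f(\p D_i)\cap\p V_j\big)\le C\int\big|d(u_i\circ f^{-1})\wedge du_j\big|\le C\sqrt K\,\|du_i\|_{L^2}\|du_j\|_{L^2}\le C\lambda .
$$
Hence we can choose the radii so that the graphs $\Gamma_0:=\bigcup\p D_i$ and $G:=\bigcup\p V_j$ miss $P$ and the singular points of $f$, all crossings are transverse and simple, and
\begin{equation}\label{eq:crossings}
\#\big(f(\Gamma_0)\cap G\big)\lesssim\lambda .
\end{equation}
Discard every $D_i$ contained in another $D_k$, and every $V_j$ contained in another $V_k$. Then the faces of $\Gamma_0$ inside $\bigcup D_i$ are discs, and so are the faces of $G$ inside $\bigcup V_j$. These faces have mass at most $a$. Any other face of $\Gamma_0$ lies in one piece of a neck, and so it also has mass at most $a$.

Our cover consists of the balls $D_i$ and the pieces of necks. Its cells have $\omega_{r,\eta}$-area at most $a+\eta$. The walls not in $\Gamma_0$ lie in the interior of $\bigcup D_i$, and $\Gamma$ lies in the interior of $\bigcup V_j$. Any two of the curves making up $\Gamma$ and $G$ meet in $O(1)$ points, since they lift to Euclidean circles or lines. So, after a small perturbation keeping the bisectors bisecting, $\Gamma\cup G$ is a graph with $\lesssim1$ edges.

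\step{Step 3: Replacing $f$ by a Hamiltonian map.}
Put $X=f(\Gamma_0)$. Add arcs missing $P$ to $X\cup G$ until all faces are discs. Next erase, one at a time, edges not in $X$ having different faces on their two sides. Prune the hanging trees, and push the remaining new edges off $G$. We obtain a graph $\hat X\supset X$ whose faces are discs, one in each face of $X$, with no new edges inside the disc faces of $X$. By Euler's formula it has $\lesssim1$ edges once bivalent vertices are suppressed. By \eqref{eq:crossings} it crosses $G$ in $\lesssim\lambda$ points.

Now erase from $\hat X$, one at a time, edges separating a face without points of $P$ from another face. This gives a graph $Y$ each of whose faces is a disc, meets $P$, and has mass at most $a$.

Since $f$ and $\psi$ are isotopic relative to $P$, there is a smooth isotopy $\chi_t$, compactly supported in $\Sigma\setminus P$, with $\chi_0=\mathrm{id}$ and $\chi_1\psi(\Gamma_0)=X$. Put $Y_0=\chi_1^{-1}(Y)$ and $Y_t=\chi_t(Y_0)$. After a modification near the vertices, we may assume that $\chi_t$ preserves $\omega$ near the vertices of $Y_0$. We claim that there is a Hamiltonian diffeomorphism $\chi$ of $(\Sigma,\omega_{r,\eta})$, with Hofer norm $O(\eta)$ as $\eta\to0$, such that
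\begin{equation}\label{eq:Y}
\#\big(\chi(Y_0)\cap G\big)\lesssim\lambda .
\end{equation}

In each face of $Y$ choose a point of $P$, and join it to every side of an edge bordering this face. The joining arcs can be taken disjoint except at their common endpoint, missing the other points of $P$, and each crossing $G$ in $\lesssim\lambda$ points. To find them, follow a spanning tree dual to the subdivision of the face by $G$. The isotopy $\chi_t\chi_1^{-1}$ carries them to similar arcs for $Y_t$. Let $B$ be the union of the discs of radius $2r$ around $P$. We take $r$ so small that $B$ misses $G$, $Y$ and the support of $\chi_t$, and meets the arcs only in their final segments.

Attach half-infinite cylinders of infinite area to $(\Sigma\setminus B,\omega)$, and call the resulting surface $S$. The arcs extend to disjoint bands of infinite area in $S$, one on each side of each edge of $Y_t$. Let $s_e(t)$ be the signed area swept out by an edge $e$ up to time $t$, and fix a large constant $R$. Push fingers of areas $Rt$ and $Rt+s_e(t)$ from $e$ into its two bands, choosing the sides so that the total area swept out by $e$ is zero. We get an isotopy of $Y_0$ in $S$ with zero flux through every edge. It is therefore induced by a compactly supported Hamiltonian $H_t$ on $S$. Its final graph crosses $G$ in $\lesssim\lambda$ points.

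The form $\eta^{-1}\omega_{r,\eta}$ equals $\omega$ outside $B$, and the area of each component of $B$ with respect to it tends to infinity as $\eta\to0$. So for small $\eta$ a neighborhood of the support of $H_t$ embeds symplectically into $(\Sigma,\eta^{-1}\omega_{r,\eta})$, by the identity on $\Sigma\setminus B$. The Hamiltonian $\eta H_t$ generates the required map $\chi$.

\step{Step 4: Two applications of Lemma \ref{lem:overlay}.}
Consider the graph
$$
\Xi:=\chi\big(\chi_1^{-1}(\hat X)\cup\psi(\Gamma)\big).
$$
It contains $\chi(Y_0)$. It has $\lesssim1$ edges, because the walls not in $\Gamma_0$ run through disc faces of $\Gamma_0$, and no edges were added to the corresponding faces of $X$. The faces of $\chi(Y_0)$ are discs of area at most $a+\eta$. After a small perturbation of $\chi$, apply the lemma to $\Xi$ and $G$ in a slightly smaller closed disc inside each face. By \eqref{eq:Y}, we obtain a map $\sigma_1$, supported in the union of these discs, such that $\psi_1:=\sigma_1\chi\psi$ satisfies
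$$
\#\big(\psi_1(\Gamma)\cap G\big)\lesssim\lambda .
$$

We may assume that $\Gamma\cap\psi_1(\Gamma)$ misses $G$. The faces of $G$ which meet $\Gamma$ are discs of area at most $a+\eta$. In each of them, $\Gamma$ has $\lesssim1$ edges and $\psi_1(\Gamma)$ has $\lesssim\lambda$ edges. Applying the lemma in slightly smaller discs, we obtain $\sigma_2$ with $\#\big(\sigma_2(\Gamma)\cap\psi_1(\Gamma)\big)\lesssim\lambda$.

Let $\phi$ be a generic small perturbation of $\sigma_2^{-1}\psi_1$. Then $\#(\Gamma\cap\phi(\Gamma))\lesssim\lambda$, and by (S3),
$$
\gamma(\phi\psi^{-1})\le4(a+\eta)+O(\eta)<5a
$$
when $\eta$ is small.
\end{proof}

\subsection{From intersections to bars: proof of Proposition \ref{prop:count}}
Fix $0<\eps<1$. For a non-degenerate symplectomorphism $\phi$, the quotient $\CF(\phi)/\fm\CF(\phi)$ is the $\F_2$-vector space with basis $\Fix(\phi)$. Denote by $\bar x$ the image of $x$ in this quotient, and set
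$$
Z(\phi):=\{\bar x\mid dx\in T^\eps\fm\CF(\phi)\},\qquad B(\phi):=\{\bar x\mid T^\eps x\in d\CF(\phi)\}.
$$
The decomposition into bars shows that $B\subset Z$ and
\begin{equation}\label{eq:dim}
\dim Z+\dim B=\#\Fix(\phi).
\end{equation}
Moreover, $Z/B$ has a basis formed by the generators of the bars longer than $\eps$: two for each finite bar and one for each infinite bar. In particular, $b_\eps(\phi)\le\dim Z/B$. We measure the distance between subspaces of a vector space by the metric
$$
\Delta(U,U'):=\dim(U+U')/(U\cap U').
$$

The next lemma uses the map which appears in Seidel's exact sequence \cite{Se}. We need only its leading term, and not the exactness.

\begin{Lemma}\label{lem:twist}
Let $g\ge1$, and let $\phi$ be a non-degenerate symplectomorphism. Let $c$ be a simple closed curve which contains no fixed points and meets $\phi(c)$ transversely in $k$ points. Let $\tau$ be a model Dehn twist supported in a sufficiently thin neighborhood of $c$, and let $\phi'=\tau^{\pm1}\phi$. Then $\phi'$ is non-degenerate, $\Fix(\phi')$ is the union of $\Fix(\phi)$ and $k$ new points, and
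$$
\Delta\big(Z(\phi),Z(\phi')\big)\le2k,\qquad\Delta\big(B(\phi),B(\phi')\big)\le2k .
$$
\end{Lemma}

\begin{proof}
In Darboux coordinates $(\vartheta,y)\in\R/\Z\times[-\delta,\delta]$ on a neighborhood $U$ of $c$, we have $\tau^{\pm1}(\vartheta,y)=(\vartheta\pm h(y/\delta),y)$. The profile $h$ goes from $0$ to $1$, satisfies $h(-s)=1-h(s)$, and has positive derivative except where its value is close to $0$ or $1$. The fixed points outside $U$ do not change. A fixed point $x\in U$ of $\phi'$ satisfies $y(\phi(x))=y(x)$. For small $\delta$, this equation defines $k$ short arcs transverse to $c$. On each of them $\vartheta(x)-\vartheta(\phi(x))$ is nearly constant and stays away from $\Z$. Hence each arc carries exactly one fixed point, and it is non-degenerate.

Let $(\phi_-,\phi_+)$ be $(\phi,\tau\phi)$ or $(\tau^{-1}\phi,\phi)$, so that $\phi_+=\tau\phi_-$. Inserting the standard local model from \cite[Sec.~1.2]{Se}, we obtain a Lefschetz fibration over $\R\times S^1$ with fiber $\Sigma$, one critical point, and monodromies $\phi_-$ and $\phi_+$ at the input and output ends. (This fixes the direction of $\tau$.) It carries a closed fiberwise symplectic form $\Omega$ of non-negative curvature, and it agrees with the flat fibration of $\phi$ away from $U$. Take a generic almost complex structure preserving the horizontal distribution. Then every holomorphic section $u$ has $\int u^*\Omega\ge0$, and equality forces $u$ to be horizontal; see \cite[Sec.~2]{Se}.

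At one of the two ends all fixed points lie outside $U$. So the horizontal sections are exactly the constant sections through the points of $\Fix(\phi)$. These are regular and have zero energy. Counting rigid sections of energy less than one, with weights $T^{\int u^*\Omega}$, we get a map
$$
\Phi\colon\CF(\phi_-)\to\CF(\phi_+)
$$
whose reduction modulo $\fm$ is the coordinate inclusion or the coordinate projection.

This is a chain map modulo $T^1$. Indeed, only the singular fiber can contain spheres. If $c$ is contractible, this fiber contains an embedded sphere with $c_1=1$. Bubbling it off lowers the index of the remaining section by at least two, and so does not occur in moduli spaces of dimension at most one. If $g=1$ and $c$ is non-contractible, the singular fiber is a nodal sphere of area one, which is excluded by the energy bound. In all other cases there are no spheres.

Since $\eps<1$, the reduction of $\Phi$ maps $Z$ into $Z$ and $B$ into $B$. In the case of the inclusion, $Z(\phi)\subset Z(\phi')$ and $B(\phi)\subset B(\phi')$. In the case of the projection, $Z(\phi')\subset Z(\phi)\oplus\F_2^k$ and $B(\phi')\subset B(\phi)\oplus\F_2^k$. In both cases the two codimensions add up to $k$, by \eqref{eq:dim}. The lemma follows.
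\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
Put $k=\#(\Gamma\cap\phi(\Gamma))$. Let $\mathcal W$ be the set of bidegrees $(\alpha,j)$ and $(\alpha,j+1)$ such that $\phi$ has a bar longer than $\eps/2$ in bidegree $(\alpha,j)$.

\step{Step 1: Rotating a cell.}
For a cell $A$ and an integer $m\ge1$, we define a Hamiltonian diffeomorphism $R_{A,m}$. Choose action-angle coordinates $(\vartheta,y)$ on a neighborhood of $A$ in which the walls of $A$ are level sets of $y$. The map $R_{A,m}$ is a product of Dehn twists along disjoint level sets, placed very close to the walls and symmetrically around them:
\begin{itemize}
\item if $A$ is a disc, take $m$ positive twists along $\p A$;
\item if $A$ is a contractible annulus, take $m$ positive twists along one boundary circle and $m$ negative twists along the other;
\item if $A$ is a non-contractible annulus, take $m$ positive twists along each boundary circle and $2m$ negative twists along the bisector.
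\end{itemize}
In each case $R_{A,m}$ is the time-one map of a Hamiltonian which is a function of $y$ near $A$, has slope $\pm m$ in $A$ away from the walls, and is locally constant away from $A$. In the third case, its values on the two sides of $A$ agree because the two halves have equal area. The Hofer norm of $R_{A,m}$ is at most $4ma$.

Put $\phi'=R_{A,m}\phi$. Applying Lemma \ref{lem:twist} at most $4m$ times, we see that $\phi'$ is non-degenerate, $\Fix(\phi)\subset\Fix(\phi')$, and
\begin{equation}\label{eq:Delta}
\Delta\big(Z(\phi),Z(\phi')\big)\le8mk,\qquad\Delta\big(B(\phi),B(\phi')\big)\le8mk .
\end{equation}

\step{Step 2: Every fixed point leaves $\mathcal W$.}
Let $x\in\Fix(\phi)$, and let $A$ be a cell containing $x$. The flow generating $R_{A,m}$ rotates a neighborhood of $x$ by $\pm m$ full turns. We claim that the bidegree of $x$, as a fixed point of $R_{A,m}\phi$, lies in $\mathcal W$ for at most $Cw$ values of $m$.

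If $A$ is contractible, the class of $x$ is unchanged and its index changes by $\pm2m$, so the claim is clear. Otherwise, the new class is the conjugacy class of $\xi c^{m}$, where $\xi\in\pi_1(\Sigma,x)$ is the old orbit and $c\ne1$ is a suitably oriented core of $A$. On the torus, the claim is again clear.

For $g\ge2$, use the background metric to lift $\xi$ and $c$ to $\mathrm{SL}(2,\R)$, and diagonalize $c$. Then $\operatorname{tr}(\xi c^m)=s\mu^m+t\mu^{-m}$ for some $s,t\in\R$, where $\mu\ge\mu_0>1$ and $\mu_0$ depends only on the metric. If the class has length at most $w$, then
$$
2\le|s\mu^m+t\mu^{-m}|\le2e^{w/2}.
$$
The ratio of the two terms has absolute value in $[1/2,2]$ for only $O(1)$ values of $m$. For the other values, the larger term has absolute value in $[1,4e^{w/2}]$, which leaves $O(w)$ possibilities. This proves the claim.

Consequently, there is $M\le Cw$ such that every fixed point of $\phi$ has bidegree outside $\mathcal W$ for some $R_{A,m}\phi$ with $m\le M$. We take $C_0$ so large that $4Ma<\eps/2$.

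\step{Step 3: Linear algebra.}
Let $\phi'=R_{A,m}\phi$ with $m\le M$. Let $\Pi_{A,m}$ be the coordinate projection onto the span of the fixed points of $\phi'$ whose bidegrees lie outside $\mathcal W$. The subspaces $Z(\phi')$ and $B(\phi')$ are graded. By (S1), their quotient is concentrated in $\mathcal W$. Therefore $\Pi_{A,m}Z(\phi')\subset B(\phi')$. By \eqref{eq:Delta}, the condition
\begin{equation}\label{eq:Pi}
\Pi_{A,m}z\in B(\phi)
\end{equation}
holds on a subspace of $Z(\phi)$ of codimension at most $16mk$.

Enumerate these projections as $\Pi_1,\dots,\Pi_L$, where $L\le nM$. They preserve the span of $\Fix(\phi)$, and by Step 2 the product $\prod_i(1-\Pi_i)$ vanishes on it. For $z\in Z(\phi)$, set $z_0=z$ and $z_i=(1-\Pi_i)z_{i-1}$. Impose successively the conditions $\Pi_iz_{i-1}\in B(\phi)$. Since $B(\phi)\subset Z(\phi)$, each condition ensures that $z_i\in Z(\phi)$ and $z_i\equiv z$ modulo $B(\phi)$. By \eqref{eq:Pi}, each costs at most $16Mk$ dimensions. As $z_L=0$, a subspace of $Z(\phi)$ of codimension at most $16nM^2k$ lies in $B(\phi)$. Hence
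$$
b_\eps(\phi)\le\dim Z(\phi)/B(\phi)\le16nM^2k .\qedhere
$$
\end{proof}

This completes the proof of Theorem \ref{thm:intrinsic}, and of Theorem \ref{thm:main} for $g\ge1$.

\subsection{Proof of Theorem \ref{thm:main} for the sphere}
We move the problem to the torus. Let $W$ be an integer of size $C(1+\|\varphi\|)$, with $C$ large. Put $\eps'=\eps/(6W)$, and define $a$ by \eqref{eq:a} with $\eps'$ and $W$ in place of $\eps$ and $w$. Take $(\psi,\nu)$ and $p$ from Proposition \ref{prop:approx}. Then $\psi$ is supported in the interior of a closed disc $D\supset P$ whose complement is a small neighborhood of $p$.

Replace this complement by a one-holed torus of the same area, and extend $\psi$ by the identity. We get a marked map on $\T^2$ with stretch factor $\lambda(\psi,P\cup\{p\})\le e^{\htop(\varphi)+1}$. Choose $r$ and $\eta$ for it as in \eqref{eq:core}, and equip both surfaces with the forms $\omega_{r,\eta}$, which agree on $D$.

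\step{Step 1: Indices.}
The mean indices of the fixed points of $\psi$ in $D$, computed for an isotopy supported in $D$, lie in an interval of length $C(1+\|\psi\|)$. To see this, compose a generating isotopy on $S^2$ with rotations so that it fixes $p$. This multiplies its $C^1$-length by a bounded factor and adds at most a constant. The new vector field $X_t$ vanishes at $p$, so $|X_t(x)|\le\|X_t\|_{C^1}\dist(x,p)$. The unit frame on $S^2\setminus\{p\}$ given by stereographic projection has connection form of size $O(1/\dist(x,p))$. Hence the linearized flow turns in this frame at the rate $O(\|X_t\|_{C^1})$. Finally, changing the isotopy of the plane $S^2\setminus\{p\}$ shifts all mean indices by the same amount. Mean indices do not depend on the area form.

Perturb a Hamiltonian generating $\psi$ on $D$ to a non-degenerate one which, near $\p D$, is a small multiple of the action coordinate. Extend it by small Morse functions, with one critical point outside $D$ on the sphere and three on the torus. Denote the time-one maps by $\psi_S$ and $\psi_T$; they are within $\gamma$-distance $a$ of $\psi$. All orbits of $\psi_T$ are contractible, and their indices lie among $W$ consecutive integers. Thus \eqref{eq:core} gives
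\begin{equation}\label{eq:torus}
b_{3\eps'}(\psi_T)\le C(W/\eps')^Ne^{\htop(\varphi)} .
\end{equation}

\step{Step 2: Comparing the differentials.}
Use the same almost complex structure on $D$ in both surfaces, cylindrical near $\p D$. Let $u$ be a Floer cylinder with both ends in $D$. Capping its ends in $D$ gives a sphere; let $\kappa$ be its degree. If $u$ leaves $D$, then $\kappa>0$. Indeed, the energy of the part of $u$ outside $D$ equals $\kappa$ plus a boundary term, and this term is non-positive by the integrated maximum principle \cite[Lemma~7.2]{AS}.

On the torus, $\kappa=0$. So the part of the differential of $\psi_T$ between the fixed points in $D$ is the matrix $d_0$ counting cylinders contained in $D$. The corresponding part for $\psi_S$ is $d_0+\sum_{\kappa>0}d_\kappa$, where the change of index under $d_\kappa$ differs by $4\kappa$ from that under $d_0$. Hence the latter matrix is block triangular, with at most $W$ non-zero diagonal blocks, which together form $d_0$.

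\step{Step 3: Comparing the barcodes.}
We use a matrix form of the subadditivity of bar counts; cf.\ \cite{BPPPSS}. For a matrix $E$ over $\Lambda_0$, let $n_s(E)$ be the number of its invariant factors of valuation at most $s$. This number does not increase on passing to a submatrix, and drops by at most two when one row and one column are deleted. For a complex with $n$ generators,
$$
b_s\le n-2n_s(d)\le2b_s .
$$

We claim that $n_{Ws}\big(d_0+\sum d_\kappa\big)\ge n_s(d_0)$. Diagonalize the diagonal blocks, and keep only the rows and columns of the diagonal entries of valuation at most $s$. We obtain a square matrix $E_0+E_1$ of size $n_s(d_0)$, with $E_0$ diagonal and $E_1$ strictly block triangular. The entries of its inverse
$$
\sum_{i<W}(-E_0^{-1}E_1)^iE_0^{-1}
$$
have valuation at least $-Ws$. So all its invariant factors have valuation at most $Ws$, proving the claim.

Accounting for the generators outside $D$, we conclude that $b_{Ws}(\psi_S)\le2b_s(\psi_T)+10$. By (S1) and Proposition \ref{prop:approx},
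$$
b_\eps(\varphi)\le b_{\eps/2}(\psi_S)\le2b_{3\eps'}(\psi_T)+10 ,
$$
and the theorem follows from \eqref{eq:torus}.\qed

\section{Examples}

We close with examples showing that each ingredient of \eqref{eq:main} is needed.

\begin{Example}[The exponential factor]
Let $\varphi$ have positive entropy, e.g., a transverse homoclinic point. If \eqref{eq:main} held with $e^{\kappa\htop}$ for some $\kappa<1$, then applying it to the iterates would give $\hbar(\varphi)\le\kappa\htop(\varphi)$. This contradicts \eqref{eq:CGG}.
\end{Example}

\begin{Example}[The polynomial factor]
On $\T^2=\R^2/\Z^2$, let $\varphi$ be generated by $H(x,y)=s\sin(2\pi nx)$ with $s>0$. Its entropy is zero. The contractible orbits are the critical points, with actions $\pm s$. For small $s$ the barcode in the contractible class is that of the function $H$. By continuity in $s$, it therefore has $2(n-1)$ bars of length $2s$ for every $s$.

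For $s=1$, Hofer's norm of $\varphi$ is at most $2$, while $b_1(\varphi)\to\infty$ as $n\to\infty$. So $\|\varphi\|$ cannot be dropped from \eqref{eq:main} or replaced by Hofer's norm. In Theorem \ref{thm:intrinsic}, the growth is accounted for by long bars in non-contractible classes of length about $n$.

For $s=n^{-2}$, the norm $\|\varphi\|$ stays bounded, while $b_\eps(\varphi)\ge2(n-1)$ for $\eps=n^{-2}$. So a positive power of $1/\eps$ is also necessary.
\end{Example}

\end{document}
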